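\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\frakh}{\mathfrak{h}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Nilsolitons, Einstein Cusps, and Collapse]{Nilsolitons,
Einstein Cusps, and Collapse with Negative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

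\begin{abstract}
We show that every nilpotent Lie group $N$, whether or not it admits a
soliton metric, has complete Einstein extensions: each left-invariant
metric on $N$ is the conformal infinity of exactly one complete
$N$-invariant Einstein metric on $\R\times N$. We show, assuming no
symmetry, that every Einstein cusp of bounded curvature is asymptotic
to an Einstein solvmanifold which is determined by the fundamental
group of the cusp. We use the soliton derivation to prove that a
complete manifold with $\sec\ge-\kappa$ and $\ric\le-g$ has a point
where the injectivity radius is bounded below in terms of $\kappa$ and
the dimension. This extends the Kazhdan--Margulis and
Heintze--Margulis theorems to negative Ricci curvature, and it removes
the diameter bound from a theorem of Rong.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Overview}
An inner product $Q$ on a nilpotent Lie algebra $\frakn$ is a {\em
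normalized nilsoliton} if $\Ric+I$ is a derivation of $\frakn$. Let
$N$ be the simply connected group of $\frakn$, and identify inner
products on $\frakn$ with left-invariant metrics on $N$. If $L$ is the
positive multiple of $\Ric+I$ with $\tr L^2=1$, then
$g=dt^2+Q(e^{2tL}\cdot,\cdot)$ is a homogeneous metric on $\R\times N$
with $\ric=-g$. We call it the {\em Einstein solvmanifold} of the
nilsoliton. This correspondence is due to J.\ Heber and J.\ Lauret
(\cite{heber}, \cite{lauret01}).

The correspondence has two limitations. First, it leaves out many
groups. T.\ Payne expressed the soliton condition as a linear system
built from the root vectors of the structure constants, and showed that
even a filiform algebra with a positive derivation may have no soliton
metric (\cite{payne}). One would like to know what Einstein geometry
such a group carries. Second, the correspondence concerns homogeneous
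spaces only. Nilpotent groups appear in every manifold that collapses
with bounded curvature (\cite{cfg}), and one would like to know what
nilsolitons have to say about general Einstein manifolds, and about
general manifolds of negative Ricci curvature.

In this work we address both points. Our main tool is a positive
operator $D$ that Lauret attached to every nilpotent Lie algebra
(\cite{lauret10}); it is the soliton derivation when a soliton exists.
The operator defines a weighted volume on the space of inner products.
This function was introduced by C.\ B\"ohm and R.\ Lafuente, who used it
to study homogeneous Ricci flows and Einstein manifolds with cocompact
symmetry (\cite{bl18}, \cite{bl23}). We apply it to manifolds that have
no cocompact symmetry, or no symmetry at all.

\subsection{Summary of Results}
A metric Lie algebra is a {\em limit of $\frakn$} if its structure
constants in an orthonormal basis are limits of the structure constants
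of $\frakn$ in a sequence of bases. Among the normalized nilsolitons
that are limits of $\frakn$ there is exactly one, up to isometric
isomorphism, for which $\tr(\Ric+I)$ is least. This is known from real
geometric invariant theory (see \cite{bl21}), and it also follows from
Lemma \ref{limit} and Corollary \ref{backward} below. We denote this
nilsoliton by $\nu(\frakn)$, the least trace by $\delta(\frakn)$, and
the Einstein solvmanifold of $\nu(\frakn)$ by $\calS(\frakn)$.

Our first theorem says that the obstructions to Einstein extensions
disappear in cohomogeneity one.

\begin{theorem}\label{extension}
Let $N$ be a simply connected nilpotent Lie group of dimension $n\ge2$,
and let $Q_\infty$ be any inner product on $\frakn$. There is exactly
one smooth family $Q(t)$, $t\in\R$, of inner products on $\frakn$ such
that the metric $g=dt^2+Q(t)$ on $\R\times N$ satisfies
\[ \ric=-g \qquad\text{and}\qquad
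\lim_{t\to\infty}e^{-2t/\sqrt n}Q(t)=Q_\infty . \]
The metric $g$ is complete and has bounded curvature. As $t\to-\infty$,
the pointed manifolds $(\R\times N,g,(t,e))$ converge smoothly to
$\calS(\frakn)$. The Lie algebra of $\nu(\frakn)$ is isomorphic to
$\frakn$ if and only if $N$ admits a soliton metric.
\end{theorem}

When $N$ does admit a soliton metric, A.\ Thompson constructed one
inhomogeneous Einstein metric on $\R\times N$, all of whose orbits are
homothetic to the soliton (\cite{thompson}; see that paper for earlier
special cases). Theorem \ref{extension} covers all metrics on all
nilpotent groups, including the characteristically nilpotent ones. It
is proved in Sections \ref{ode} and \ref{existence}.

In Section \ref{cusps} we drop the symmetry. An {\em Einstein cusp} is
a complete Riemannian manifold with boundary $(E,g)$, with $\ric=-g$
and bounded sectional curvature, that is homeomorphic to
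$(-\infty,0]\times\Sigma$ for a closed connected manifold $\Sigma$, in
such a way that the diameter of $\{s\}\times\Sigma$ in $E$ tends to zero
as $s\to-\infty$. For example, every end of a complete finite-volume
Einstein manifold of pinched negative curvature is an Einstein cusp
after scaling (\cite{bgs}).

\begin{theorem}\label{cuspthm}
Let $E$ be an Einstein cusp of dimension $n+1\ge3$. Then a subgroup of
finite index in $\pi_1(E)$ is a lattice in a simply connected nilpotent
Lie group $N$ of dimension $n$, and the following hold.
\begin{enumerate}
\item As a point $p$ goes to infinity in $E$, the universal cover of
$E$, based at a lift of $p$, converges smoothly to $\calS(\frakn)$.
\item The set of points at distance at least $r$ from $\partial E$ has
volume $\exp\big(-(\sqrt{\delta(\frakn)}+o(1))\,r\big)$.
\end{enumerate}
Conversely, every infranilmanifold of dimension at least two is the
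cross-section of an Einstein cusp in a complete Einstein manifold.
\end{theorem}

The assertion about $\pi_1(E)$ is standard collapsing theory. What is
new is that the geometry at infinity is homogeneous, and that the
fundamental group determines it. Einstein four-manifolds with
prescribed cusp models are constructed in \cite{liliu}.

In Sections \ref{bochner} and \ref{collapse} we drop the Einstein
equation as well.

\begin{theorem}\label{thick}
For every $m\ge2$ and $\kappa>0$ there is
$\varepsilon=\varepsilon(m,\kappa)>0$ with the following property. Let
$(M,g)$ be a complete connected Riemannian $m$-manifold with
\[ \sec\ge-\kappa \qquad\text{and}\qquad \ric\le-g, \]
and let $\Gamma$ be a discrete group of isometries of $M$. Then some
ball of radius one in $\Gamma\backslash M$ has volume at least
$\varepsilon$. Moreover, $M$ has a point where the injectivity radius
is at least $\varepsilon$.
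\end{theorem}

For symmetric spaces of noncompact type this is the theorem of Kazhdan
and Margulis (\cite{km}), and for manifolds of negative sectional
curvature it is due to Heintze and Margulis (see \cite{gromov}). J.\
Cao, J.\ Cheeger and X.\ Rong treated closed manifolds that carry a
metric of nonpositive sectional curvature with negative Ricci curvature
at a point (Corollary 2.4 of \cite{rong02}). With no sign condition on
the sectional curvature, Rong proved a lower volume bound for closed
manifolds that depends also on an upper bound for the diameter
(\cite{rong98}; another proof is in \cite{huang}). The diameter bound
makes the collapse take place along a single nilpotent structure.
Theorem \ref{thick} needs no diameter bound, compactness or finiteness
of volume. To our knowledge it is new even for closed Einstein
manifolds. Example \ref{sharp} shows that it becomes false if
$\ric\le-g$ is weakened to $\ric<0$.

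The isometry group of a closed manifold of negative Ricci curvature is
finite by Bochner's theorem. Taking it for $\Gamma$, we get a bound of
Hurwitz type. Earlier bounds, such as that of \cite{katsuda}, involve
the diameter and the injectivity radius.

\begin{corollary}\label{hurwitz}
A closed connected $m$-manifold with $\sec\ge-\kappa$ and $\ric\le-g$
has at most $\vol(M)/\varepsilon(m,\kappa)$ isometries.
\end{corollary}

We prove Theorem \ref{thick} by showing that a random walk leaves the
thin part. For homogeneous spaces this strategy comes from \cite{em}
and \cite{glm}. The difficulty in our setting is that the logarithm of
the volume of a nonabelian nilpotent orbit need not be subharmonic. The
volume weighted by $D$ has this property, and it bounds the true volume
from below.

\section{Preliminaries}\label{prelim}

\subsection{The space of inner products}
Let $\frakn$ be a nilpotent Lie algebra of dimension $n\ge1$ with
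bracket $\mu$, and let $\calP$ be the space of inner products on
$\frakn$. We represent the velocity of a path $Q(t)$ in $\calP$ by the
$Q$-symmetric endomorphism $L=\frac12Q^{-1}Q'$, and we put
$\la A,B\ra=\tr AB$. Then $\calP$ is a simply connected symmetric space
of nonpositive curvature. Its geodesics are the curves $Qe^{2sA}$, and
the acceleration of a path is $L'$. We write $d$ for the distance on
$\calP$. For a fixed basis $X_1,\dots,X_n$, let
$v(Q)=|X_1\wedge\dots\wedge X_n|_Q$. The function $\log v$ has gradient
$I$ and is affine along geodesics.

Let $\Ric=\Ric_Q$ be the Ricci endomorphism of $(\frakn,Q)$, and let
$S(Q)=-\tr\Ric_Q$. Take an orthonormal basis of eigenvectors of a
symmetric map $A$, with eigenvalues $a_i$ and structure constants
$\alpha_{ij}^k$. The formula for the Ricci curvature in terms of root
vectors (Section 3 of \cite{payne}) gives
\begin{equation}\label{roots}
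\begin{split}
\la\Ric,A\ra&=\tfrac12\sum_{i<j,\,k}(\alpha_{ij}^k)^2(a_k-a_i-a_j),\\
S(Qe^{2sA})&=\tfrac12\sum_{i<j,\,k}(\alpha_{ij}^k)^2
e^{2s(a_k-a_i-a_j)}.
\end{split}
\end{equation}
Hence $S$ has gradient $2\Ric$, and $|\Ric|\le\sqrt3\,S$. The function
$S$ is convex, and so is $\log S$ if $\frakn$ is nonabelian. We have
$\Hess S(A,A)=0$ exactly when $A$ is a derivation. Since $S$ is
invariant under automorphisms, $\tr(\Ric\circ B)=0$ for every
derivation $B$.

For a normalized nilsoliton $\nu$ we write $D_\nu=\Ric+I$. By the last
remark, $\tr D_\nu^2=\tr D_\nu$. The eigenvalue vector of $D_\nu$ is
orthogonal to the root vectors
$\varepsilon_i+\varepsilon_j-\varepsilon_k$ with $\alpha_{ij}^k\ne0$,
and by \eqref{roots} it differs from $(1,\dots,1)$ by a combination of
them. It is thus the orthogonal projection of $(1,\dots,1)$ to a
rational subspace, so $\tr D_\nu$ is rational.

\subsection{The weighted volume}
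The group $GL(\frakn)$ acts on brackets by
$p\cdot\mu=p\,\mu(p^{-1}\cdot,p^{-1}\cdot)$. The next theorem collects
results from Section 2 of \cite{lauret10}. In the notation of that
paper, $\mu$ lies in the stratum $\mathcal S_\beta$ and
$D=I+\beta/\|\beta\|^2$.

\begin{theorem}[\cite{lauret10}]\label{strata}
A nonabelian nilpotent Lie algebra has a basis $X_1,\dots,X_n$ and a
diagonal matrix $D$ with rational entries $0<d_1\le\dots\le d_n$ and
$\tr D^2=\tr D<n$, with the following properties.
\begin{enumerate}
\item[(a)] The structure constant $\alpha_{ij}^k$ vanishes unless
$d_k\ge d_i+d_j$.
\item[(b)] Let $\mu_0$ be the graded part of $\mu$, which keeps only
the constants with $d_k=d_i+d_j$. Let $G$ be the group of matrices $p$
that commute with $D$ and satisfy $\prod_d|\det p_d|^{d-1}=1$, where
$p_d$ is the block of $p$ on the $d$-eigenspace. Then $0$ is not in the
closure of $G\cdot\mu_0$.
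\end{enumerate}
\end{theorem}

For abelian $\frakn$ we take $D=I$ and any basis. Put
$\sigma=n-\tr D=|D-I|^2$. Since $\tr D=\tr D^2\le(\tr D)^2$, we have
$\tr D\ge1$. The inequality is strict when $n\ge2$, so that then
$\sigma<n-1$.

By (a), the span $\frakn_j$ of $X_j,\dots,X_n$ is an ideal. With
$d_0=0$, define the {\em logarithmic weighted volume}
\begin{equation}\label{udef}
u(Q)=\sum_{j=1}^n(d_j-d_{j-1})\log|X_j\wedge\dots\wedge X_n|_Q .
\end{equation}
Its coefficients are nonnegative, so $u$ is nondecreasing in $Q$. Its
gradient is $D_Q=\sum(d_j-d_{j-1})\pi_j$, where $\pi_j$ is the
$Q$-orthogonal projection to $\frakn_j$. The map $D_Q$ has the same
eigenvalues as $D$, so $u$ is Lipschitz with constant $\sqrt{\tr D}$.
Let $Q_0$ be the inner product that makes the basis orthonormal. The
next two lemmas are known in substance (\cite{bl18}, \cite{bl21}).

\begin{lemma}\label{weighted}
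For all $Q$ we have $\la\Ric_Q,D_Q\ra\ge0$ and
$S^2\le\sigma|\Ric|^2$. For each $b$ there is a constant $C$, depending
on $\frakn$, its basis and $b$, such that $S(Q)\le b$ implies
\begin{equation}\label{volbound}
\log v(Q)\ge u(Q)-C\ge-\sqrt{\tr D}\;d(Q_0,Q)-C .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\frakn$ is nonabelian. Write
$Q=Q_0(p\cdot,p\cdot)$, where $p$ preserves each $\frakn_j$. Then $p$
carries $(\mu,Q,D_Q)$ to $(p\cdot\mu,Q_0,D)$, and $p\cdot\mu$ satisfies
(a). Now \eqref{roots} gives the first inequality. It implies
$S\le\la\Ric,D_Q-I\ra\le\sqrt\sigma\,|\Ric|$.

Write the block diagonal part of $p$ as $c^{-1}\bar p$ with $c>0$ and
$\bar p\in G$. Then $u(Q)-\log v(Q)=\sigma\log c$, and the graded part
of $p\cdot\mu$ is $c\,\bar p\cdot\mu_0$. By (b), a bound on $S(Q)$
bounds $c$ from above.
\end{proof}

\begin{lemma}\label{limit}
Let $\nu$ be a normalized nilsoliton that is a limit of $\frakn$, and
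suppose that $\tr D_\nu\le\tr D$. Then $D_\nu$ has the same eigenvalues
as $D$, and $\nu$ is determined by $\frakn$ up to isometric
isomorphism.
\end{lemma}

\begin{proof}
Assume again that $\frakn$ is nonabelian. As $O(n)$ is compact, we may
take $\nu=\lim p_i\cdot\mu$ with $p_i$ as in the last proof. Then $\nu$
satisfies (a), so $\la\Ric_\nu,D\ra\ge0$ and
\[ |D_\nu-D|^2=\tr D_\nu-\tr D-2\la\Ric_\nu,D\ra\le0 . \]
Thus $D_\nu=D$. In particular $\nu$ is its own graded part, so
$\nu=\lim c_i\,\bar p_i\cdot\mu_0$ with $\bar p_i\in G$.

Since $\Ric_\nu=D-I$ is orthogonal to the Lie algebra of $G$, the
vector $\nu\ne0$ has minimal norm in its $G$-orbit. Its real and
complex orbits are therefore closed (\cite{rs}), and some homogeneous
$G$-invariant polynomial of positive degree is nonzero at $\nu$.
Evaluating this polynomial shows that $c_i$ tends to some
$c\in(0,\infty)$. So $\nu/c$ is a minimal vector in the closure of
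$G\cdot\mu_0$. Such vectors form a single orbit of $G\cap O(n)$
(\cite{rs}), and $c$ is fixed by $S(\nu)=\sigma$.
\end{proof}

\section{The Einstein equation in cohomogeneity one}\label{ode}

Let $n\ge2$, let $Q(t)$ be a path in $\calP$ with velocity $L$, and put
$H=\tr L=(\log v)'$. By the Gauss, Riccati and Codazzi equations, the
metric $g=dt^2+Q(t)$ satisfies $\ric=-g$ if and only if
\begin{align}
L'+HL&=\Ric+I,\label{E1}\\
H'&=1-|L|^2,\label{E2}\\
\tr(L\circ\ad_X)&=0\quad\text{for all $X\in\frakn$.}\label{E3}
\end{align}
The trace of \eqref{E1} is $H'=n-S-H^2$. Given \eqref{E1}, Equation
\eqref{E2} is therefore equivalent to
\begin{equation}\label{constraint}
H^2-|L|^2=n-1-S .
\end{equation}
We call a solution {\em entire} if it is defined on $\R$; these give
the complete metrics. The equations are invariant under $t\mapsto-t$.

\begin{theorem}\label{entire}
An entire solution satisfies
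\[ |L|\le1,\qquad S\le\sigma,\qquad 0<\tr D-1\le H^2\le n . \]
Either $H'>0$ everywhere, or $H$ is constant and $g$ is the Einstein
solvmanifold of a normalized nilsoliton $\nu=(\frakn,Q(0))$ with
$D_\nu=HL$ and $\tr D_\nu=H^2$.
\end{theorem}

\begin{proof}
Since $H'\le n-H^2$, a solution with $|H|>\sqrt n$ somewhere would blow
up in finite forward or backward time. So $H^2\le n$.

Let $y=|L|^2$. By \eqref{E1}, $y'=S'+2H(1-y)$. Also
\[ S''=\Hess S(L,L)+2\la\Ric,L'\ra
=\Hess S(L,L)+2|L'|^2+Hy'-2H' . \]
Combining these with \eqref{E2}, we get
\begin{equation}\label{yeq}
v^{-1}(vy')'=y''+Hy'=\Hess S(L,L)+2|L'|^2+2y(y-1).
\end{equation}
Suppose that $y(t_0)>1$. Reversing time if necessary, we may assume
$y'(t_0)\ge0$. By \eqref{yeq}, $y$ is then nondecreasing on
$[t_0,\infty)$, so $H'\le1-y(t_0)<0$ there. This is impossible because
$H$ is bounded. Thus $y\le1$ and $H'\ge0$.

If $H'(t_0)=0$, then $y$ has the maximum value one at $t_0$. By
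\eqref{yeq}, $L'(t_0)=0$ and $L(t_0)$ is a derivation, and then
$\Ric+I=HL$ at $t_0$. The geodesic with the same initial data as $Q(t)$
now solves \eqref{E1}, so it coincides with $Q(t)$. This is the second
alternative.

If $\frakn$ is nonabelian, put $z=\log S$. The convexity of $\log S$,
Equation \eqref{E1} and Lemma \ref{weighted} give
\begin{equation}\label{zeq}
z''+Hz'\ge\frac2S\la\Ric,\Ric+I\ra\ge2\Big(\frac S\sigma-1\Big).
\end{equation}
If $S(t_0)>\sigma$, we may again assume $z'(t_0)\ge0$. Then $z$ is
nondecreasing on $[t_0,\infty)$, and $z''+\sqrt n\,z'$ is bounded below
there by a positive constant. Hence $z\to\infty$. But $S\le n$ by
\eqref{constraint}. So $S\le\sigma$, and \eqref{constraint} gives
$H^2\ge n-1-\sigma$.
\end{proof}

These bounds and \eqref{E1} show that an entire solution has bounded
curvature. They also show that $H$ has constant sign.

\begin{corollary}\label{backward}
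Suppose that $Q(t)$ is an entire solution with $H>0$. Then
$\nu(\frakn)$ exists, $\delta(\frakn)=\tr D$, and
$(\R\times N,g,(t,e))$ converges smoothly to $\calS(\frakn)$ as
$t\to-\infty$. The eigenvalues of $L$ tend to those of $D/\sqrt{\tr D}$.
\end{corollary}

\begin{proof}
Let $H_-=\inf H=\lim_{t\to-\infty}H$. For $t\le0$ we have
$\log v\le H_-t+C$ and $d(Q(0),Q(t))\le|t|$. By \eqref{volbound},
$H_-^2\le\tr D$.

Let $t_i\to-\infty$, and write the bracket and the path $Q(t_i+t)$ in a
$Q(t_i)$-orthonormal basis. By Theorem \ref{entire}, a subsequence
converges to a nilpotent bracket and an entire solution for it. The
metrics converge smoothly in exponential coordinates. The limit has
$H\equiv H_-$, so it is the Einstein solvmanifold of a normalized
nilsoliton $\nu$ with $\tr D_\nu=H_-^2$. Lemma \ref{limit} applies to
$\nu$, and it shows also that no limit has smaller trace.
\end{proof}

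\section{Einstein extensions of all nilpotent groups}\label{existence}

\subsection{Solutions on a half-line}

\begin{lemma}\label{halfline}
Let $\frakn$ be nonabelian and let $S(Q_*)\le\sigma$. Then
\eqref{E1}--\eqref{E3} have a solution on $(-\infty,0]$ with
$Q(0)=Q_*$, $S\le\sigma$ and $1\le H\le\sqrt n$.
\end{lemma}

\begin{proof}
Let $\phi=\min\{1,(n-1)/S\}$. Fix $T>0$ and consider on $[-T,0]$ the
problem
\[ L'+HL=\phi\Ric+I,\qquad L(-T)=0, \]
with $Q(-T)$ arbitrary. The trace gives $1-H^2\le H'\le n-H^2$, so
$\tanh(t+T)\le H\le\sqrt n$. The right side of the equation is bounded
in terms of $n$. It follows that $|L|\le C(n)$, and the solution exists
on all of $[-T,0]$. The continuous map $Q(-T)\mapsto Q(0)$ moves points
of $\calP$ a bounded distance. It is thus properly homotopic to the
identity along geodesics, so it has degree one and is onto. Choose a
solution with $Q(0)=Q_*$.

As in \eqref{zeq}, we have $z''+Hz'\ge2(\phi S/\sigma-1)$. This is
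positive where $S>\sigma$, because $\sigma<n-1$. Since $z'(-T)=0$ and
$S(Q_*)\le\sigma$, the maximum of $S$ cannot exceed $\sigma$. Hence
$\phi=1$ and \eqref{E1} holds. By \eqref{E1}, the derivative of
$v\tr(L\circ\ad_X)$ is $v\tr((\Ric+I)\circ\ad_X)=0$. As $L(-T)=0$,
Equation \eqref{E3} holds too.

Let $T\to\infty$. A subsequence converges to a solution of \eqref{E1}
and \eqref{E3} on $(-\infty,0]$ with the stated bounds. The bounded
function $\Theta=H^2-|L|^2-(n-1-S)$ satisfies $\Theta'=-2H\Theta$ by
\eqref{E1}, so $v^2\Theta$ is constant. Since $v\to0$ as
$t\to-\infty$, we get $\Theta=0$, which is \eqref{constraint}.
\end{proof}

\subsection{Proof of Theorem \ref{extension}}
Let $L_0$ be the trace-free part of $L$. Equation \eqref{constraint}
reads
\begin{equation}\label{tracefree}
|L_0|^2+\tfrac{n-1}{n}(n-H^2)=S .
\end{equation}
When $0\le H\le\sqrt n$, it follows that
\begin{equation}\label{nearhyp}
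|L-I/\sqrt n|^2=|L_0|^2+\tfrac1n(\sqrt n-H)^2\le S .
\end{equation}

\begin{proof}[Existence]
If $\frakn$ is abelian, take $Q(t)=e^{2t/\sqrt n}Q_\infty$. Otherwise,
for large $j$ Lemma \ref{halfline} gives a solution $Q_j$ on
$(-\infty,j]$ with $Q_j(j)=e^{2j/\sqrt n}Q_\infty$. Let $\eta=1/(12n)$.
Wherever $S\le\eta$, the estimate \eqref{nearhyp} gives
\[ (\log S)'=2\la\Ric,L\ra/S\le-2/\sqrt n+2\sqrt{3S}\le-1/\sqrt n . \]
So for large $j$ there is $t_j<j$ with $S(Q_j(t_j))=\eta$ and
$S\le\eta e^{-(t-t_j)/\sqrt n}$ on $[t_j,j]$. The path
$q_j(t)=e^{-2t/\sqrt n}Q_j(t)$ has velocity $L-I/\sqrt n$ and ends at
$Q_\infty$. By \eqref{nearhyp},
\begin{equation}\label{rate}
d(q_j(t),Q_\infty)\le C(n)\,e^{-(t-t_j)/(2\sqrt n)}
\qquad\text{for $t_j\le t\le j$.}
\end{equation}
In particular the $q_j(t_j)$ lie in a compact set. Since
$\eta=e^{-2t_j/\sqrt n}S(q_j(t_j))$, the $t_j$ are bounded. A
subsequence of the $Q_j$ thus converges to an entire solution, which
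has the required limit by \eqref{rate}.

This solution has $H>0$, so Corollary \ref{backward} describes it as
$t\to-\infty$. If $N$ admits a soliton metric, we may apply the same
corollary to its Einstein solvmanifold, and we find that $\nu(\frakn)$
is that soliton. The converse is clear.
\end{proof}

\begin{proof}[Uniqueness]
We use a concavity property of the Jacobi--Maupertuis action. Take two
entire solutions with the same $Q_\infty$. Both have $H$ bounded
between positive constants, so we may parametrize both by
$\tau=\log v\in\R$. For $s\in[0,1]$, let $Q_s(\tau)$ be the geodesic
from the first solution to the second at parameter $\tau$. Let $\xi$
and $\Lambda$ be its velocities in $s$ and in $\tau$. Then $\tr\xi=0$.
Put
\[ a=n-1-S,\qquad b=1-|\Lambda|^2,\qquad \ell=-\sqrt{ab}. \]
At $s=0$ and $s=1$ we have $\Lambda=L/H$ and $a=H^2b>0$. The function
$a$ is concave in $s$. So is $b$, because nonpositive curvature gives
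$\partial_s^2|\Lambda|^2\ge2|\nabla_\tau\xi|^2$. Hence $a$ and $b$ are
positive and $\ell$ is convex in $s$. At $s=0$ and $s=1$, Equation
\eqref{E1} gives
\[ e^\tau\partial_s\ell
=e^\tau\big(H^{-1}\la\Ric,\xi\ra+\la L,\nabla_\tau\xi\ra\big)
=\frac{d}{d\tau}\big(e^\tau\la L,\xi\ra\big). \]
Therefore $f(\tau)=e^\tau\la L,\xi\ra\big|_{s=0}^{s=1}$ is
nondecreasing. It tends to zero as $\tau\to-\infty$, since $|L|\le1$
and $|\xi|$ grows at most linearly.

We claim that $f\to0$ as $\tau\to\infty$ also. With $q=e^{-2\tau/n}Q$
and a dot for $d/d\tau$, both solutions satisfy
\[ \dot q=2qL_0/H,\qquad
\dot L_0=-L_0+e^{-2\tau/n}(\Ric_q)_0/H . \]
Here \eqref{tracefree} expresses $H$ as a smooth function of
$\tr L_0^2$ and $e^{-2\tau/n}S(q)$, and it shows that
$L_0=O(e^{-\tau/n})$. Let $x$ and $y$ be the differences of the
matrices $q$ and $L_0$ for the two solutions. They tend to zero, and
for large $\tau$,
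\[ |\dot x|\le C|y|+Ce^{-\tau/n}|x|,\qquad
|\dot y+y|\le Ce^{-\tau/n}(|x|+|y|). \]
Suppose that $|x|+|y|=O(e^{-c\tau})$ with $c\ge0$, and let
$c'=\min\{c+1/n,3/4\}$. The second inequality gives
$y=O(e^{-c'\tau})$. The first, integrated from infinity, then gives
$x=O(e^{-c'\tau})$. After finitely many steps we reach $c=3/4$. Thus
$f=e^\tau\tr(y\xi)=O(e^{-\tau/2})$, as claimed.

It follows that $f\equiv0$, so $\ell$ is affine in $s$ for every
$\tau$. This forces $b$ to be affine in $s$, and so
$\nabla_\tau\xi=0$. Since $|\xi|\to0$ at infinity, $\xi=0$. The two
solutions then differ by a translation of $t$, which must be trivial
because they have the same $Q_\infty$.
\end{proof}

\section{Einstein cusps}\label{cusps}

We use the fibration theorem of collapsing theory for a
one-dimensional base, together with the construction of a nearby
invariant metric. See \cite{fukaya89} and Sections 2--4 of \cite{cfg}.

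\begin{theorem}[\cite{fukaya89}, \cite{cfg}]\label{models}
Let $(M_i,g_i,p_i)$ be $(n+1)$-manifolds that converge to $(\R,0)$ in
the pointed Gromov--Hausdorff sense. Suppose that the curvature and
each of its covariant derivatives are uniformly bounded on relatively
compact balls about $p_i$ whose radii tend to infinity. Then for large
$i$ there are neighborhoods $U_i$ of $p_i$ and metrics $\bar g_i$ on
$U_i$, with $\bar g_i-g_i\to0$ in every $C^k$ norm, as follows. The
universal cover of $(U_i,\bar g_i)$ is
\[ \big((-T_i,T_i)\times N_i,\ dt^2+Q_i(t)\big),\qquad T_i\to\infty, \]
where $N_i$ is a simply connected nilpotent Lie group and $(0,e)$ lies
over $p_i$. The deck group preserves $t$, normalizes $N_i$, and meets
$N_i$ in a lattice of finite index. The level sets of $t$ in $U_i$ have
uniformly bounded second fundamental forms, and their intrinsic
diameters tend to zero.
\end{theorem}

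\begin{proof}[Proof of Theorem \ref{cuspthm}]
Let $\zeta$ be minus the distance from $\partial E$. A ray that
minimizes the distance from $\partial E$ meets every slice
$\{s\}\times\Sigma$. Hence $(E,p)$ converges to $(\R,0)$ as
$p\to\infty$, with $\zeta-\zeta(p)$ converging to the coordinate. The
Einstein equation bounds the derivatives of the curvature. So Theorem
\ref{models} gives for each distant point $p$ a {\em model}
$(U_p,dt^2+Q_p(t))$, whose errors tend to zero as $p\to\infty$. We
orient it so that $t$ approximates $\zeta-\zeta(p)$.

The smallest slab $[s_1,s_2]\times\Sigma$ that contains the part
$|t|\le1$ of $U_p$ lies in $U_p$. That part is a deformation retract of
$U_p$, and the slab is one of $E$. It follows that
$\pi_1(U_p)\to\pi_1(E)$ is an isomorphism. The lattice of the model is
the maximal nilpotent normal subgroup $\Gamma$ of $\pi_1(E)$
(\cite{auslander}). By Mal'cev's rigidity theorem we may identify the
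nilpotent groups of all models with one group $N\supset\Gamma$.

By the Gauss equation, $S(Q_p(0))$ is bounded. The models satisfy
\eqref{E1}--\eqref{E3} up to errors that tend to zero with all their
derivatives. So along any sequence $p_i\to\infty$, a subsequence of the
models converges to an entire solution on a limit of $\frakn$. The
pointed universal covers of $E$ converge smoothly to the same metric.
We call these the {\em limit solutions}.

We first show that all limit solutions have the same constant $H$. Let
\[ \calV(s)=\vol\{s-1\le\zeta\le s\},\qquad
\theta(s)=\log\calV(s+1)-\log\calV(s). \]
The function $\theta$ is continuous. Along a convergent sequence of
models, $\theta(\zeta(p_i)+s)$ converges locally uniformly to the
function $\theta_\infty(s)$ formed in the same way from
$\calV_\infty(s)=\int_{s-1}^s v\,dt$. By Theorem \ref{entire} there are
two cases. In the first, $v$ is strictly log-convex. Then so is
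$\calV_\infty$, and $\theta_\infty$ is strictly increasing. In the
second, $\theta_\infty\equiv H$, and $H^2$ is rational.

Suppose that $\theta$ has no limit as $s\to-\infty$. Choose $c'<c$
strictly between its lower and upper limits, with $c^2$ irrational.
There are intervals $[s_i,s_i']$ tending to $-\infty$ on which
$\theta\le c$, with $\theta(s_i)=c$ and $\theta(s_i')=c'$. Take a limit
solution based at points with $\zeta=s_i$. It has $\theta_\infty(0)=c$,
so $\theta_\infty$ is strictly increasing. But $s_i'-s_i$ stays away
from zero by uniform convergence, so $\theta_\infty\le c$ on an
interval to the right of zero. This is a contradiction. Thus $\theta$
has a limit $H_\infty$. Every limit solution is then the Einstein
solvmanifold of a nilsoliton $\nu$ with $\tr D_\nu=H_\infty^2$. Since
$\calV$ is bounded by volume comparison, $H_\infty>0$.

To identify $\nu$ we compare different models. Fix $T>0$, let $p$ be a
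distant point, and let $\tilde p'$ be the point $(-T,e)$ of its model.
Take the model at the image $p'$ of $\tilde p'$, based at $\tilde p'$.
We claim that
\begin{equation}\label{compare}
d\big(Q_p(-T),Q_{p'}(0)\big)\le C_0(n)
\end{equation}
when $p$ is sufficiently distant. Let $Q$ be either of these inner
products. Near $\tilde p'$ both models have $S\le n$ and $|L|\le2$,
because this holds with room to spare in all limit solutions. The
exponential map of $N$ is a diffeomorphism, and the bound on $S$ makes
the left-invariant metric uniformly comparable to the Euclidean one on
the unit ball of $(\frakn,Q)$. So for $\gamma=\exp X\in\Gamma$, the
numbers
\[ \min\{1,|X|_Q\}\qquad\text{and}\qquad
\min\{1,\operatorname{dist}(\tilde p',\gamma\tilde p')\} \]
are comparable, with constants depending only on $n$. The second does
not depend on the model. As $p\to\infty$, the lattice $\Gamma$ becomes
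arbitrarily dense in $(N,Q)$. Hence $\log\Gamma$ contains a basis
arbitrarily close to a fixed small multiple of a $Q$-orthonormal basis.
Applying the comparison to this basis bounds the other inner product by
$C(n)Q$. This proves \eqref{compare}.

Starting from a distant point and iterating $p\mapsto p'$, we get inner
products $Q^j$ on $\frakn$ with $S(Q^j)\le n$,
\begin{gather*}
d(Q^j,Q^{j+1})\le T+1+C_0,\\
\log v(Q^{j+1})-\log v(Q^j)\le-TH_\infty+1+\sqrt n\,C_0 .
\end{gather*}
Apply \eqref{volbound}, and let first $j$ and then $T$ tend to
infinity. We obtain $H_\infty\le\sqrt{\tr D}$. By Lemma \ref{limit},
every limit solution is $\calS(\frakn)$, and
$H_\infty^2=\delta(\frakn)$. This proves (1), and (2) follows from
$\theta\to H_\infty$.

Conversely, an infranilmanifold is the quotient of a nilpotent group
$N$ by a subgroup of $N\rtimes A$, where $A$ is a finite group of
automorphisms. Choose $Q_\infty$ invariant under $A$. By uniqueness,
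the metric of Theorem \ref{extension} is invariant under $N\rtimes A$,
so it descends to the quotient. By Corollary \ref{backward}, $L$ is
uniformly positive definite near $t=-\infty$. So the diameters of the
level sets tend to zero there.
\end{proof}

\section{A Bochner inequality for nilpotent Killing algebras}
\label{bochner}

We extend $u$ to positive semidefinite forms by giving it the value
$-\infty$ on degenerate ones. Since $d_1>0$, the extension is
continuous, and it is still nondecreasing. The next theorem is a local
form of an inequality of B\"ohm and Lafuente (\cite{bl23}). We need to
allow the Killing fields to have zeros.

\begin{theorem}\label{subharmonic}
Let $\frakn\ne0$ be a nilpotent Lie algebra of Killing fields on a
connected Riemannian manifold $B$ with $\ric\le-\lambda g$, where
$\lambda>0$. Let $Q_x(X,Y)=g(X(x),Y(x))$. Then the function
$x\mapsto u(Q_x)$ is finite and smooth on a dense open set, where
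\[ \Delta\,u(Q_x)\ge\lambda\tr D\ge\lambda . \]
\end{theorem}

\begin{proof}
Let $x$ be in the dense open set where the dimension of the space
$\frakn(x)$ of values is locally constant. Suppose that $X\in\frakn$
vanishes at $x$, and let $A=\nabla X(x)$. The map $\ad_X$ acts on the
jets $(Y(x),\nabla Y(x))$ through the skew-symmetric map $A$. Being
also nilpotent, $\ad_X$ is zero, so $A$ vanishes on $\frakn(x)$. Near
$x$ we can write $X=\sum f_aY_a$ with $Y_a\in\frakn$ and smooth $f_a$
vanishing at $x$, so the image of $A$ lies in $\frakn(x)$. Hence $A=0$
and $X=0$. This shows that $Q_x$ is positive definite.

Now let $x$ be any point where $Q_x$ is positive definite. Let $\frakh$
be an ideal with a $Q_x$-orthonormal basis $Y_1,\dots,Y_k$, and put
$\varphi=\log|Y_1\wedge\dots\wedge Y_k|$. Bochner's formula
$\frac12\Delta|Y|^2=|\nabla Y|^2-\ric(Y,Y)$ gives, at $x$,
\begin{equation}\label{logdet}
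\Delta\varphi+\sum_a\ric(Y_a,Y_a)
=\sum_a|\nabla Y_a|^2-\tfrac12\sum_{a,b}|\nabla g(Y_a,Y_b)|^2 .
\end{equation}
The same identity holds on the local $\frakn$-orbit $O$ through $x$. We
compare the two right sides. With $e$ running over an orthonormal basis
of the normal space of $O$, let
$\Xi=\sum_{a,b,e}g(\nabla_eY_a,Y_b)^2$. In passing from $O$ to $B$, the
first sum increases by at least $2\Xi$, because $\nabla Y_a$ is
skew-symmetric. The subtracted term increases by at most $2\Xi$. So the
right side for $B$ is at least that for $O$.

On $O$ the function $\varphi$ is constant, since
$X\varphi=\tr(\ad_X|_\frakh)=0$ for $X\in\frakn$. The Ricci
endomorphism of $O$ at $x$ is $\Ric_{Q_x}$. If $\pi$ is the orthogonal
projection to $\frakh$, we conclude that
\[ \Delta\varphi\ge\la\Ric_{Q_x},\pi\ra+\lambda\tr\pi . \]
Summing over the ideals $\frakn_j$ with the nonnegative coefficients of
\eqref{udef} gives
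$\Delta u\ge\la\Ric_{Q_x},D_{Q_x}\ra+\lambda\tr D$. The first term is
nonnegative by Lemma \ref{weighted}.
\end{proof}

\section{Collapse with negative Ricci curvature}\label{collapse}

Let $M$ and $\Gamma$ be as in Theorem \ref{thick}. The two curvature
hypotheses imply $\sec\le(m-2)\kappa$. Run the Ricci flow for a short
time $t_0(m,\kappa)$. The new metric is uniformly bi-Lipschitz to $g$,
and all derivatives of its curvature are uniformly bounded
(\cite{shi}). It is $\Gamma$-invariant by uniqueness of the flow
(\cite{chenzhu}). Since
$(\partial_t-\Delta)\Ric=\Rm*\Ric$ is bounded, the maximum principle
shows that the Ricci curvature stays below $-1/2$ if $t_0$ is small.
After rescaling, we may therefore assume that
\[ \ric\le-\lambda g,\qquad |\nabla^k\Rm|\le A_k\quad(k\ge0), \]
where $\lambda>0$ and the $A_k$ depend only on $m$ and $\kappa$, and
$A_0$ is as small as we like. In this section, {\em uniform} means
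depending only on $m$ and $\kappa$. In a sequence, the manifold and the
group may change from term to term.

\subsection{Short returns in the frame bundle}
Let $P$ be the quotient by $\Gamma$ of the orthonormal frame bundle of
$M$. It is a manifold, because $\Gamma$ acts freely on frames. Each
$\xi$ in $V=\R^m\oplus\mathfrak{so}(m)$ defines a vector field on any
orthonormal frame bundle, the sum of a standard horizontal field and a
fundamental vertical field. Let $\Phi_\xi$ be its time-one flow.

For $f\in P$, let $g_f$ be the pullback of $g$ to the ball
$B_{10}\subset\R^m$ by the exponential map at a frame representing $f$.
These metrics form a uniformly precompact family in the smooth
topology. The frame bundle of $g_f$ maps to $P$, compatibly with the
flows $\Phi_\xi$, and the standard frame $e$ at the origin goes to $f$.
For a small uniform $r_0$, the map $\xi\mapsto\Phi_\xi e$ is a chart on
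$|\xi|<10r_0$. The set
\[ Z(f)=\{\xi\in V : |\xi|<r_0,\ \Phi_\xi f=f\} \]
is finite and contains zero. It has the following properties. The
vectors in (Z2)--(Z4) are uniformly small, the maps are defined using
$g_f$, and all their derivatives are uniformly bounded.
\begin{enumerate}
\item[(Z1)] An integer multiple of an element of $Z(f)$ lies in $Z(f)$
if its norm is less than $r_0$.
\item[(Z2)] Define $\xi*\eta$ by $\Phi_{\xi*\eta}e=\Phi_\eta\Phi_\xi e$.
This product is injective in $\eta$, preserves $Z(f)$, and satisfies
$\xi*\eta=\xi+\eta+O(|\xi||\eta|)$.
\item[(Z3)] For a unit vector $w\in\R^m$, write $fw=\Phi_wf$. Define
$\psi$ by $\Phi_{\psi(\xi)}\Phi_we=\Phi_w\Phi_\xi e$. Then $\psi$ is
uniformly bi-Lipschitz near zero, $\psi(0)=0$, and $\xi\in Z(f)$ if and
only if $\psi(\xi)\in Z(fw)$.
\item[(Z4)] Let $\gamma_\xi:B_9\to B_{10}$ be the exponential map of
$g_f$ at the frame $\Phi_\xi e$. Then $\gamma_0$ is the identity, and
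$\gamma_\xi^*g_f=g_f$ when $\xi\in Z(f)$.
\end{enumerate}

We measure collapse at scale $r$ by the Borel function
\[ F_r(f)=-\log\#\{\xi\in Z(f):|\xi|<r\}\le0 . \]
Cover the ball of radius $2r$ in $V$ by a bounded number of balls of
radius $r/4$. If one of them contains $\xi\in Z(f)$, then for small $r$
the map $\eta\mapsto(-\xi)*\eta$ injects its points of $Z(f)$ into the
ball of radius $r$. Thus $F_r-F_{2r}$ is uniformly bounded. With (Z3),
this gives uniform constants $r_1$ and $C_1$ such that
\begin{equation}\label{step}
|F_r(fw)-F_r(f)|\le C_1\qquad\text{for $r\le r_1$ and $|w|=1$.}
\end{equation}

\subsection{Regular scales}
Let $\rho(f,r)$ be the largest $k$ such that $Z(f)$ contains vectors
$\xi_1,\dots,\xi_k$ of norm less than $r$ with
$|\xi_1\wedge\dots\wedge\xi_k|>\frac12|\xi_1|\cdots|\xi_k|$. It is
nondecreasing in $r$ and at most $\dim V$. For $R\ge1$, we call $(f,r)$
{\em $R$-regular} if
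\[ Rr\le r_1\qquad\text{and}\qquad\rho(f,r/R)=\rho(f,Rr)>0 . \]

If $r_i\to0$, then a subsequence of the sets $r_i^{-1}Z(f_i)$ converges
in the pointed Hausdorff sense. By (Z1) and (Z2), the limit is a closed
subgroup of $V$.

\begin{lemma}\label{regular}
Let $r_i\to0$ and $r_i^{-1}Z(f_i)\to W$. If $(f_i,r_i)$ is
$R_i$-regular with $R_i\to\infty$, then $W$ is a nonzero linear
subspace. Conversely, if $W$ is a nonzero linear subspace, then for
each $R$ the pair $(f_i,r_i)$ is $R$-regular for large $i$.
\end{lemma}

\begin{proof}
For the first statement we may assume that $k=\rho(f_i,r_i)$ is
constant. Integer multiples of $k$ vectors realizing
$\rho(f_i,r_i/R_i)$ converge to $k$ independent lines, so $W$ contains
a subspace $W_0$ of dimension $k$. If $W\ne W_0$, then $W$ contains a
nonzero vector orthogonal to $W_0$, and hence $k+1$ nonzero orthogonal
vectors. Approximating them gives $\rho(f_i,R_ir_i)>k$, a
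contradiction.

For the converse, let $k=\dim W$. Approximating a short orthogonal
basis of $W$ gives $\rho(f_i,r_i/R)\ge k$. If $\rho(f_i,Rr_i)>k$
infinitely often, replace the vectors realizing it by integer multiples
with norms between $r_i$ and $2Rr_i$. In the limit we get more than $k$
independent vectors in $W$, which is impossible.
\end{proof}

The next lemma is a rescaled version of a result of K.\ Fukaya
(\cite{fukaya88}). It rests on the contraction of commutators used by
Zassenhaus. By the {\em jet} of a Killing field $X$ we mean the value
at $e$ of its lift to the frame bundle, which is
$(X(0),\nabla X(0))\in V$.

\begin{lemma}\label{killing}
Suppose that $r_i\to0$, that $g_{f_i}\to g_\infty$ smoothly, and that
$r_i^{-1}Z(f_i)$ converges to a linear subspace $W$. Then $W$ is the
space of jets of a nilpotent Lie algebra of Killing fields of
$(B_9,g_\infty)$.
\end{lemma}

\begin{proof}
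Given $\xi\in W$, choose $\xi_i\in Z(f_i)$ with $\xi_i/r_i\to\xi$. The
maps $(\gamma_{\xi_i}-\mathrm{id})/r_i$ converge smoothly to a vector
field $X_\xi$. By (Z4) it is a Killing field, and its jet is $\xi$.

Define $c_i(\xi,\eta)$, using $g_{f_i}$, by
\[ \Phi_{c_i(\xi,\eta)}e=\Phi_{-\xi}\Phi_\eta\Phi_\xi\Phi_{-\eta}e . \]
The map $c_i$ takes pairs of small elements of $Z(f_i)$ into $Z(f_i)$,
and $|c_i(\xi,\eta)|\le C|\xi||\eta|$. It converges smoothly to the
corresponding map $c_\infty$ for $g_\infty$. For small $\xi,\eta\in W$,
let $a$ and $b$ be the time-one flows of $X_\xi$ and $X_\eta$. Their
lifts commute with the flows $\Phi$, and $ae=\Phi_\xi e$,
$be=\Phi_\eta e$. Hence
\begin{equation}\label{commutator}
\Phi_{c_\infty(\xi,\eta)}e=b^{-1}aba^{-1}e .
\end{equation}
Choosing $\eta_i$ for $\eta$ as above, we see that
$r_i^{-2}c_i(\xi_i,\eta_i)$ converges to the jet of $[X_\eta,X_\xi]$.
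Since $\lfloor1/r_i\rfloor c_i(\xi_i,\eta_i)$ lies in $Z(f_i)$, this
jet lies in $W$. So the fields $X_\xi$ form a Lie algebra.

If it is not nilpotent, then by Engel's theorem some $\ad X_\eta$ is
not nilpotent. Scale $\eta$ to be small, and let $\Psi:V\to V$ be the
differential of $c_\infty(\cdot,\eta)$ at zero. By \eqref{commutator},
$\Psi$ acts on $W$ as $\exp(\ad X_\eta)-I$, which is not nilpotent.
Write $V=V_0\oplus V_1$, with $\Psi$ nilpotent on $V_0$ and invertible
on $V_1$. Then $W\cap V_1\ne0$. Choose $\alpha>0$ and norms on the
summands so that $\|\Psi\xi\|\le\alpha\|\xi\|$ on $V_0$ and
$\|\Psi\xi\|\ge4\alpha\|\xi\|$ on $V_1$. Use the maximum of these norms
on $V$.

The elements $\eta_i'=\lfloor1/r_i\rfloor\eta_i$ of $Z(f_i)$ converge
to $\eta$. For large $i$, on vectors of size $O(r_i)$ the map
$c_i(\cdot,\eta_i')$ at least halves the Euclidean norm, and it differs
from $\Psi$ by at most $\alpha\|\xi\|$. So it preserves the set of such
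vectors $\xi=\xi^0+\xi^1\ne0$ with $\|\xi^0\|\le\|\xi^1\|$. This set
meets $Z(f_i)$, because $W\cap V_1\ne0$. Iterating, we get nonzero
elements of the finite set $Z(f_i)$ that tend to zero, a contradiction.
\end{proof}

\subsection{A random walk}
Let $\omega_f$ be the harmonic measure of $(B_1,g_f)$ seen from the
origin. It is a probability measure on the unit sphere, whose density
depends continuously on the metric. For a Borel function $F\le0$ on
$P$, define
\[ KF(f)=\int F(fw)\,d\omega_f(w). \]
A {\em word} $\mathbf w=(w_1,\dots,w_T)$ is a finite sequence of unit
vectors, and $f\mathbf w=fw_1\cdots w_T$. Thus $K^TF(f)$ is an average
of $F(f\mathbf w)$ over words of length $T$.

\begin{lemma}\label{drift}
There are uniform $R_0$ and $T_0$ such that, if $(f,r)$ is
$R_0$-regular, then $K^TF_r(f)\ge F_r(f)+1$ for some $T$ with
$1\le T\le T_0$.
\end{lemma}

\begin{proof}
Otherwise there are $i$-regular pairs $(f_i,r_i)$ with
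\begin{equation}\label{nodrift}
K^TF_{r_i}(f_i)<F_{r_i}(f_i)+1\qquad\text{for all $T\le i$.}
\end{equation}
Pass to a subsequence so that $r_i^{-1}Z(f_i)\to W$, a nonzero subspace
by Lemma \ref{regular}. For words of a fixed length, the metrics
$g_{f_i\mathbf w}$ depend equicontinuously on $\mathbf w$. So we may
also assume that $g_{f_i\mathbf w}$ converges to a metric
$g_{\mathbf w}$ for every word. Then the compositions of the maps
$\psi$ along $\mathbf w$ converge. Let $J_{\mathbf w}$ be the
differential of the limit at zero. By (Z3),
$r_i^{-1}Z(f_i\mathbf w)\to J_{\mathbf w}W$.

By Lemma \ref{killing}, $J_{\mathbf w}W$ is the space of jets of a
nilpotent algebra of Killing fields of $g_{\mathbf w}$. For a unit
vector $w$, the exponential map of $g_{\mathbf w}$ at the frame
$\Phi_we$ pulls $g_{\mathbf w}$ back to $g_{\mathbf ww}$. Pulling back
Killing fields acts on their jets by $d\psi$, since lifted Killing
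fields are invariant under $\Phi_w$. In this way all these algebras are
identified with one nilpotent Lie algebra $\frakn\ne0$.

Each word defines two forms on $\frakn$, computed in $g_{\mathbf w}$:
\[ Q_{\mathbf w}(X,X)=|X(0)|^2,\qquad
\hat Q_{\mathbf w}(X,X)=|X(0)|^2+|\nabla X(0)|^2 . \]
The second is the positive definite form induced from $V$. The jet of a
bracket of Killing fields is bilinear in their jets, with coefficients
bounded in terms of the curvature. So $S(\hat Q_{\mathbf w})$ is bounded
independently of $\mathbf w$. Lemma \ref{weighted} and the monotonicity
of $u$ give
\begin{equation}\label{hat}
\log v(\hat Q_{\mathbf w})\ge u(\hat Q_{\mathbf w})-C
\ge u(Q_{\mathbf w})-C,
\end{equation}
with $C$ independent of $\mathbf w$.

Next we compute the limit of $F_{r_i}$. Normalize the counting measure
on $r_i^{-1}Z(f_i)$ so that the open unit ball has mass one. Since
$F_r-F_{2r}$ is bounded, these measures are locally uniformly bounded.
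Any weak limit is nonzero and supported on $W$. By (Z2), its translate
by any element of $W$ is dominated by it, so it is translation
invariant. Hence the measures converge to the Lebesgue measure on $W$
that gives the unit ball mass one. By (Z3),
\begin{equation}\label{count}
\begin{split}
F_{r_i}(f_i\mathbf w)-F_{r_i}(f_i)\ &\longrightarrow\
-\log\frac{\vol\{\xi\in W:|J_{\mathbf w}\xi|<1\}}
{\vol\{\xi\in W:|\xi|<1\}}\\
&=\log v(\hat Q_{\mathbf w})-\log v(\hat Q_\emptyset).
\end{split}
\end{equation}

Finally, apply Theorem \ref{subharmonic} to $g_{\mathbf w}$. As $A_0$
is small, $\Delta|x|^2\le4m$ on $B_2$. So
$u(Q_x)-\lambda|x|^2/4m$ is continuous with values in
$[-\infty,\infty)$ and has nonnegative Laplacian where it is finite. It
is therefore subharmonic. If $\omega_{\mathbf w}$ is the harmonic
measure of $g_{\mathbf w}$, we get
\begin{equation}\label{submean}
\int u(Q_{\mathbf ww})\,d\omega_{\mathbf w}(w)\ge
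u(Q_{\mathbf w})+\frac{\lambda}{4m}.
\end{equation}
The integral is finite even if $u(Q_{\mathbf w})=-\infty$. Indeed
$u(Q_x)$ is bounded above and is finite at some $x\in B_1$, and the
harmonic measures seen from $x$ and from the origin are comparable by
Harnack's inequality.

Let $\mathbf E_T$ be the average over words of length $T$ defined by
the measures $\omega_{\mathbf w}$. By \eqref{submean},
$\mathbf E_T\,u(Q_{\mathbf w})\to\infty$ as $T\to\infty$. By
\eqref{step}, \eqref{count} and dominated convergence,
\[ \lim_{i\to\infty}\big(K^TF_{r_i}(f_i)-F_{r_i}(f_i)\big)
=\mathbf E_T\log v(\hat Q_{\mathbf w})-\log v(\hat Q_\emptyset). \]
By \eqref{hat} the right side exceeds one for large $T$. This
contradicts \eqref{nodrift}.
\end{proof}

\begin{lemma}\label{uniformdrift}
There are uniform $R_1$ and $T_1$ such that
$K^{T_1}F_r(f)\ge F_r(f)+1$ whenever $(f,r)$ is $R_1$-regular.
\end{lemma}

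\begin{proof}
Let $C_2=1+C_1T_0$. We claim that if $(f\mathbf w,r)$ is $R_0$-regular
for all words of length at most $T$, then
\[ K^TF_r(f)\ge F_r(f)+T/T_0-C_2 . \]
For $T\le T_0$ this follows from \eqref{step}. For larger $T$, let
$T'\le T_0$ be given by Lemma \ref{drift} at $f$. By induction,
\[ K^{T'}K^{T-T'}F_r(f)\ge K^{T'}F_r(f)+(T-T')/T_0-C_2, \]
and the claim follows. Fix $T_1\ge T_0(C_2+1)$.

It remains to see that the hypothesis of the claim holds for $T=T_1$
when $R_1$ is large. If not, there are $i$-regular pairs $(f_i,r_i)$
and words $\mathbf w_i$ of length at most $T_1$ such that
$(f_i\mathbf w_i,r_i)$ is not $R_0$-regular. By Lemma \ref{regular} and
(Z3), a subsequence of $r_i^{-1}Z(f_i\mathbf w_i)$ converges to a
nonzero linear subspace. This contradicts the second part of Lemma
\ref{regular}.
\end{proof}

\subsection{Proof of Theorem \ref{thick}}

\begin{proof}
Suppose that for every $f\in P$ the set $Z(f)$ has a nonzero element of
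norm less than $r_*$. Let $\mathcal R$ be the set of numbers $r=2^{-j}$
with $R_1r_*\le r\le r_1/R_1$, and put $F=\sum_{r\in\mathcal R}F_r$.

For fixed $f$, the function $\rho(f,\cdot)$ is nondecreasing on
$[r_*,r_1]$ with values in $\{1,\dots,\dim V\}$. So $(f,r)$ is
$R_1$-regular for all but at most $b=(2\log_2R_1+1)\dim V$ elements of
$\mathcal R$. Lemma \ref{uniformdrift} and \eqref{step} give
\[ K^{T_1}F\ge F+\#\mathcal R-b-bC_1T_1 \qquad\text{on all of $P$.} \]
If $r_*$ is a sufficiently small uniform constant, the right side is at
least $F+1$. Then $0\ge K^{jT_1}F\ge F+j$ for every $j$, which is
impossible since $F$ is finite.

For this uniform $r_*$ there is thus a frame $f$ such that $Z(f)$ has
no nonzero element of norm less than $r_*$. If $\Phi_\xi f=\Phi_\eta f$
with $|\xi|,|\eta|<r_*/3$, then $\xi*(-\eta)$ is an element of $Z(f)$
of norm less than $r_*$. It is zero, and so $\xi=\eta$. The image in
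$P$ of the ball $|\xi|<r_*/3$ therefore has volume bounded below
uniformly. It lies over a ball of radius $r_*$ in
$\Gamma\backslash M$, which then also has volume bounded below
uniformly.

Undoing the rescaling and the smoothing proves the first assertion. The
second follows from the case $\Gamma=\{1\}$ and the estimate of
\cite{cgt}, which bounds the injectivity radius at a point from below
in terms of a curvature bound and the volume of the unit ball about it.
\end{proof}

\section{Examples}\label{examples}

\begin{example}\label{classical}
Abelian and Heisenberg algebras are nilsolitons, and their Einstein
solvmanifolds are the real and complex hyperbolic spaces. By Theorem
\ref{cuspthm}, an Einstein cusp with virtually abelian fundamental
group is asymptotically real hyperbolic. One whose fundamental group is
virtually a Heisenberg lattice is asymptotically complex hyperbolic,
although it is not assumed to be K\"ahler. In dimension four these are
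the only possibilities.
\end{example}

\begin{example}\label{filiform}
Let $\frakn$ be the seven-dimensional filiform algebra with
\[ [X_1,X_i]=X_{i+1}\quad(2\le i\le6),\qquad
[X_2,X_i]=X_{i+2}\quad(3\le i\le5). \]
It has no soliton metric (\cite{payne}). Replace $X_1$, $X_2$ and $X_i$
for $i\ge3$ by $sX_1$, $s^2X_2$ and $s^{i-3}X_i$, and let $s\to0$. The
bracket $[X_1,X_2]$ disappears and the other seven are unchanged. Scale
these seven constants to $\sqrt{2/5}$ and declare the basis
orthonormal. The resulting limit $\nu$ has $\Ric+I=A$, where
$A=\frac15\operatorname{diag}(1,\dots,7)$. So $\nu$ is a normalized
nilsoliton with $\tr D_\nu=28/5$.

The map $A$ is also a derivation of $\frakn$, so $S$ is constant along
a geodesic of $\calP$ with velocity $-A$. Then \eqref{volbound} gives
$\tr A\le|A|\sqrt{\tr D}$, that is, $28/5\le\tr D$. By Lemma
\ref{limit}, $\nu=\nu(\frakn)$. The group $N$ has lattices, since its
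structure constants are rational. Each of them is the fundamental group
of an Einstein cusp. Every such cusp is asymptotic to the Einstein
solvmanifold of $\nu$, whose nilradical is not isomorphic to $N$.
\end{example}

The last example shows that Theorem \ref{thick} needs a definite
negative upper bound on the Ricci curvature.

\begin{example}\label{sharp}
Let $(\Sigma,g_0)$ be a closed oriented hyperbolic surface. Choose two
holomorphic quadratic differentials with no common zero. Their real
parts define trace-free, divergence-free symmetric endomorphism fields
$h_1$ and $h_2$. For $\ell>0$ and $t\in\R/\ell\mathbb Z$, put
$h=\cos(2\pi t/\ell)h_1+\sin(2\pi t/\ell)h_2$. The average $c$ of
$|h'|^2$ over $t$ is a positive function on $\Sigma$. Let $\phi$ be a
smooth periodic solution of $2\phi''=c-|h'|^2$, and consider
\[ g_s=dt^2+g_0\big(e^{2sh+2s^2\phi I}\cdot,\cdot\big)
\qquad\text{on $(\R/\ell\mathbb Z)\times\Sigma$.} \]
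The slices have shape operator $L=sh'+O(s^2)$ and mean curvature
$H=2s^2\phi'$. Hence
\[ \ric(\partial_t,\partial_t)=-H'-|L|^2=-s^2c+O(s^3). \]
The mixed part of the Ricci tensor is
$\operatorname{div}L-dH=O(s^2)$, and the part tangent to $\Sigma$ is
$-g_0+O(s)$. So for small $s>0$, depending on $\ell$, the metric $g_s$
has $\ric<0$ and $\sec\ge-2$. Its volume is close to
$\ell\cdot\operatorname{area}(\Sigma)$, which is arbitrarily small.
\end{example}

\end{document}
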